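# Freezing of translation modes and Wigner–Dyson statistics in random-field spin chains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that random on-site fields drive a translation invariant spin-1/2 chain of length $L$ from Poisson to Wigner–Dyson level statistics at disorder strength $2^{-L/2+o(L)}$. The clean chain is any local Hamiltonian plus an arbitrarily weak, generic, translation invariant interaction that decays faster than every power of its range. The Wigner–Dyson regime extends to every fixed disorder strength, however large.

---

Level statistics is the standard diagnostic separating ergodic from many-body localized (MBL) spin chains [1]. Altland and Micklitz [2] proposed a field theory for both regimes. At weak disorder it describes $L$ momentum sectors, each with Wigner–Dyson statistics, whose superposition shows no level repulsion. The random fields couple the sectors with a strength $\sim2^L\gamma^2$, up to powers of $L$. Exponentially weak disorder $\gamma$ should therefore lock these "translation modes" into one. The argument rests on a stationary phase approximation and on the assumption that the clean chain is chaotic.

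Rigorous work since then has mostly concerned strong disorder [3–6]. On the chaotic side, a random matrix ramp of the form factor is known for special Floquet and static models [7,8], and Wigner–Dyson correlations have been found in selected sectors of an integrable chain [9]. Closest to our result, Stone, Yang and Yin [10] proved a transition from independent spectra to a single GUE spectrum for coupled Wigner matrices. They treat a fixed number of identically distributed blocks, with a coupling that is polynomially smaller than the blocks. Arbitrary Hamiltonians with a mean-field perturbation are studied in Ref. [11]. None of these results covers a spin chain whose momentum sectors are coupled by on-site fields.

Here we prove the weak disorder picture of Ref. [2], with its sharp exponent, for generic rapidly decaying interactions. Three features take the problem beyond Ref. [10]. The number of sectors diverges. The local Hamiltonian is arbitrary, so nothing is known about its fine density of states. Finally, both it and the fields may be much larger than the generic part of the interaction.

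*Model and qualitative considerations:* Take a ring of $L$ spins, with Hilbert space dimension $N=2^L$, translation operator $T$ and Pauli-$z$ operators $Z_l$. Let
$$
H=\sum_{r=1}^L\sum_{l=1}^L T^l\Phi_rT^{-l}+\gamma\sum_{l=1}^L\epsilon_lZ_l,\qquad \Phi_r=\phi_r+\lambda_r(X_r+D_r).\tag{1}
$$
The fields $\epsilon_l$ are independent standard Gaussians. The operator $\Phi_r$ acts on sites $1,\dots,r$ and does not depend on $L$. The Hermitian $\phi_r$ are arbitrary subject to $\sum_r r\|\phi_r\|<\infty$. This includes the XXZ chain with any finite-range additions.

The remaining terms make the clean interaction generic. They are drawn once, independently, and repeated on every site. Here $X_r$ is a GUE matrix with entry variance $2^{-r}$, and $D_r$ is diagonal with independent entries uniform in $[-1,1]$. The amplitudes $\lambda_r\in(0,1]$ decay faster than every power of $r$. Almost surely $\sup_r\|X_r\|<\infty$, so the tail has norm $O(\lambda_r)$.

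For the ordered levels $E_\alpha$, let $R_\alpha\in[0,1]$ be the ratio of the smaller to the larger adjacent gap, or zero if this is undefined. For continuous $f$ set $\langle f\rangle=N^{-1}\sum_\alpha f(R_\alpha)$. Let $\mu_{\rm GUE}(f)$ and $\mu_{\rm P}(f)$ be the corresponding averages for the sine and Poisson processes. They are almost sure limits over long intervals, since both processes are ergodic [12].

**Theorem.** *Assume $\ln(1/\lambda_r)=o(r/\ln^3r)$, and fix $\theta,C_0>0$. The following limits hold in probability as $L\to\infty$.*

*(a) If $2^{-(1/2-\theta)L}\le\gamma\le L^{C_0}$, then $\langle f\rangle\to\mu_{\rm GUE}(f)$.*

*(b) If $0\le\gamma\le2^{-(1/2+\theta)L}$, and moreover $\ln(1/\lambda_r)=O(\ln^br)$ for some $b$, then $\langle f\rangle\to\mu_{\rm P}(f)$.*

*(c) At $\gamma=0$, the average within any one momentum sector tends to $\mu_{\rm GUE}(f)$.*

All three statements hold for $\lambda_r=\lambda e^{-\ln^2r}$ with arbitrarily small $\lambda>0$. Parts (a) and (c) also hold for $\lambda_r=\lambda e^{-r^{0.99}}$.

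The proof treats one momentum sector as a bath for all the others. This bath imposes GUE statistics on every level that decays into it faster than the level spacing. We call states that fail to do so *dark*. The main task is to show that the fields leave almost no dark states.

*Self energy construction:* Let $P_k$ project onto momentum $2\pi k/L$. Its rank is $n_k=N/L+O(\sqrt N)$. Since $\sum_lT^lXT^{-l}=L\sum_kP_kXP_k$, we can write
$$
H=K_0+\gamma V+W,\qquad V=\sum_l(\epsilon_l-\bar\epsilon)Z_l,\qquad W=\sum_kW_k.\tag{2}
$$
Here $\bar\epsilon$ is the mean field, $K_0$ commutes with $T$, and $P_kVP_k=0$. The blocks $W_k=L\lambda_LP_kX_LP_k$ are independent GUE matrices with entry variance
$$
\sigma=\frac1{N\Lambda},\qquad\Lambda=(L\lambda_L)^{-2}.
$$
The number $\Lambda$ exceeds every power of $L$, while $\Lambda^{\ln^3L}=N^{o(1)}$.

We condition on $K_0$ and the fields, and write $\mathbb E$ for the remaining average. We may assume $\theta\le1/10$, and set $\delta=\theta/10$ and $\nu=\theta/1000$. The operator, Hilbert–Schmidt and trace norms are $\|\cdot\|$, $\|\cdot\|_2$ and $\|\cdot\|_1$.

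Single out a sector $P=P_k$ and put $K=H-W_k$. The self energy $\omega(E)$ of this sector solves
$$
\omega=\sigma\operatorname{Tr}PM,\qquad M=(K-E-\omega P)^{-1},\qquad\kappa\equiv\operatorname{Im}\omega>0.\tag{3}
$$
The solution is unique when it exists, and otherwise we set $\kappa=0$. Eliminating the other sectors gives $PMP=(A-\omega)^{-1}$, where $A=A(E)$ is the Schur complement of $K-E$ on the range of $P$.

**Proposition 1.** *Let $A$ be any Hermitian matrix of size $n\le N$, and $W_P$ a GUE matrix of entry variance $\sigma$. Suppose $\omega=\sigma\operatorname{Tr}(A-\omega)^{-1}$ with $\kappa\ge N^{-\nu}/4$. Put $\Delta=\pi\sigma/\kappa$ and fix $\ell$. The following hold uniformly in $A$ and in $|x|\le\ell\Delta$.*

*(i) In units of $\Delta$, the correlation kernel of $A+W_P$ converges uniformly to the sine kernel, up to conjugation.*

*(ii) For any fixed matrix $Y$, the density at $x$ of eigenvalues whose unit eigenvector $u$ violates*
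$$
\Big|\sigma^{-1/2}\|Y(A-\omega)u\|-\|Y\|_2\Big|\le N^{-1/4}\|Y\|_2+3N^\nu\|Y\|\tag{4}
$$
*is at most $e^{-N^\nu}$.*

Part (i) adapts the standard contour analysis [13,14], and part (ii) is related to the Gaussian eigenvector laws of Ref. [15]. We prove both in the supplementary material because we have no control over $A$.

*Above the threshold:* Call $E$ dark if $\kappa(E)\ge N^{-\nu}$ and $\|M(E)\|>N^{1-\delta}$. Let $\mathcal B$ be the set of dark energies.

**Proposition 2.** *Let $K$ be Hermitian with $\|K\|\le L^C$. Let $P$ have rank $n\in[N/2L,N]$, and let $W_P$ be a GUE matrix of variance $\sigma$ on its range. If $|\mathcal B|\le N^{-\nu}$, the eigenpairs of $K+W_P$ satisfy, uniformly in $K$,*
$$
\mathbb E\,\Big|\sum_\alpha\|P\psi_\alpha\|^2f(R_\alpha)-n\,\mu_{\rm GUE}(f)\Big|=o(n).\tag{5}
$$

The proof follows the levels of $K+W_P-\zeta P$ as functions of $\zeta$. At fixed energy they are the eigenvalues of $A(E)+W_P$. By (4), the level curves are locally parallel, so they carry the sine process from the $\zeta$ axis to the energy axis. This is the mean-field reduction that Bourgade, Erdős, Yau and Yin introduced for band matrices [16].

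**Proposition 3.** *Under the hypotheses of (a), and for the typical $K_0$ and fields specified in Sec. I below, $\mathbb E|\mathcal B|\le N^{-\theta/5}$ for every $k$.*

A dark state has almost no weight in sector $k$, and $V$ almost does not connect it to that sector. The second property is what requires $\gamma\gg N^{-1/2}$. We count such states by adding an artificial damping and showing that it spreads to all sectors.

Part (a) now follows. By Markov's inequality, Proposition 2 applies to each sector outside an event of vanishing probability. Summing (5) over $k$ and using $\sum_k\|P_k\psi_\alpha\|^2=1$ gives the claim. For (c), apply Proposition 2 inside one sector with $P=1$. Then $\|M\|\le1/\kappa$, and $\mathcal B$ is empty.

*Below the threshold:* For $\gamma\ll N^{-1/2}$, the fields move almost all levels by much less than their spacing. The spectrum is then a superposition of independent sine processes. It is Poissonian provided no sector dominates the local density of states. We obtain this from a Wegner estimate based on one term $D_r$ of polylogarithmic range. This is the only use of the extra hypothesis in (b).

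*Phenomenological consequences:* The mean gap ratio changes from $2\ln2-1\approx0.39$ to $\approx0.60$ [1] as $-\log_2\gamma/L$ decreases through $1/2$. The tail conserves momentum, so the change is caused by the $L$ random fields alone. The Poisson statistics below the threshold reflects symmetry rather than localization.

Part (a) also restricts the strong disorder prediction of Ref. [2]. At any fixed $\gamma>0$, an arbitrarily weak translation invariant perturbation with stretched exponential tails produces GUE statistics. The perturbation is chosen independently of the fields. This agrees with the avalanche picture [17], and is compatible with MBL for finite-range interactions [3,5].

*Discussion:* We have proved both the chaos of the individual sectors, which Ref. [2] assumes, and their locking at $\gamma=2^{-L/2+o(L)}$, which it derives approximately. The proof needs the generic tail, including the terms that span the ring. It does not cover strictly finite-range or exponentially decaying interactions. The tail breaks time reversal and spin conservation, which is why the unitary class appears. The theorem concerns statistics averaged over the spectrum, and makes no claim about transport or about the MBL transition of finite-range chains.

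---

# Supplementary Material

We prove Propositions 1–3 and part (b) of the Theorem. Throughout, $L$ is large and the constants $C,c$ may change from line to line.

## I. Field configurations

Let $\hat\epsilon_q=L^{-1/2}\sum_l\epsilon_le^{2\pi iql/L}$. With probability tending to one, $\max_{r\le L}\|X_r\|\le\ln L$ and, for all $s,q\not\equiv0$,
$$
\sum_l\epsilon_l^2\le2L,\qquad\sum_l(\epsilon_l-\epsilon_{l+s})^2\ge L,\qquad|\hat\epsilon_q|\ge L^{-2}.\tag{S1}
$$
This follows from Gaussian tail and small ball bounds and a union bound. We fix such data. Then $\|K_0\|\le L^C$ and $\|V\|\le2L$. The event $\|W\|>1$ has probability at most $e^{-cN}$ and is negligible in all estimates below.

For a set $\mathcal C$ of sectors write $P_{\mathcal C}=\sum_{j\in\mathcal C}P_j$ and $m(\mathcal C)=\min(|\mathcal C|,L-|\mathcal C|)$. Put $\chi=1/(10\ln^2L)$.

**Lemma A.** *For $i\ne j$, $\|P_iVP_j\|_2^2\ge NL^{-6}$. For every $\mathcal C$, the matrix $P_{\mathcal C}V(1-P_{\mathcal C})$ has at least $\chi\,m(\mathcal C)N/L$ singular values that are at least one.*

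*Proof.* Expand the projectors in powers of $T$. A nontrivial translation fixes at most $\sqrt N$ spin configurations, so
$$
\|P_iVP_j\|_2^2=(N/L)|\hat\epsilon_{i-j}|^2+O(L^2\sqrt N).
$$
This gives the first claim.

The graph on $\mathbb Z_L$ with edge weights $|\hat\epsilon_{i-j}|^2$ has Laplacian eigenvalues $\frac12\sum_l(\epsilon_l-\epsilon_{l+s})^2$. These are at least $L/2$ for $s\ne0$. The cut defined by $\mathcal C$ thus has weight at least $|\mathcal C|(L-|\mathcal C|)/2$. Hence $Y=P_{\mathcal C}V(1-P_{\mathcal C})$ obeys $\|Y\|_2^2\ge mN/5$.

Let $\Pi$ project onto the $d$ right singular vectors with singular value at least one. By Hoeffding's inequality, the eigenvalues of $V^2$ exceeding $L\ln^2L$ have sum $o(N)$. Therefore
$$
mN/5\le\operatorname{rank}Y+\|V\Pi\|_2^2\le2mN/L+dL\ln^2L+o(N),
$$
which gives the second claim. ∎

## II. Saddle points of a single sector

Here we prove Proposition 1. Let $a_i$ be the eigenvalues of $A$, and define
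$$
p(w)=\det(w-A),\qquad F(w)=w+\sigma\frac{p'(w)}{p(w)},\qquad f_x(w)=\frac{(w-x)^2}{2\sigma}+\ln p(w).
$$
Then $f_x'=(F-x)/\sigma$ and $F(\omega)=0$. Set
$$
h(s,t)=\sigma\sum_i|s+it-a_i|^{-2},\qquad y(s)=\inf\{t\ge0:h(s,t)\le1\},\qquad w_s=s+iy(s).
$$
Biane [18] showed that $y$ is continuous and that $s\mapsto F(w_s)$ is an increasing homeomorphism of $\mathbb R$. Every $w$ in the upper half plane with real $F(w)$ has $h=1$ and so lies on this curve. This proves uniqueness in (3).

**Geometry.** Since $n\sigma\le1$, Cauchy–Schwarz gives $\sigma\sum_i|s+it-a_i|^{-4}\ge h^2$. Where $y>0$, differentiating $h=1$ and using that $F(w_s)$ is real gives
$$
|(y^2)'|\le2,\qquad\frac{d}{ds}F(w_s)=\frac{|F'|^2}{\operatorname{Re}F'}\ge\operatorname{Re}F'=2y^2\sigma\sum_i|w_s-a_i|^{-4}\ge2y^2.\tag{S2}
$$
Within distance $\kappa^2/4$ of $\operatorname{Re}\omega$ we thus have $y^2\ge\kappa^2/2$ and $|y'|\le2/\kappa$. For $|x|\le\ell\Delta$, the solution $\omega_x=w_{s_x}$ of $F=x$ lies within $N^{-1/2}$ of $\omega$.

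Put $g_x=\operatorname{Re}f_x(\omega_x)$ and $\rho=N^{-1/3}$. We have
$$
\partial_s\operatorname{Re}f_x(w_s)=\frac{F(w_s)-x}\sigma,\qquad\partial_t\operatorname{Re}f_x(s+it)=\frac t\sigma(h-1),\qquad\frac{\partial(1/h)}{\partial(t^2)}\ge1.
$$
So $\operatorname{Re}f_x$ is convex along the curve, with minimum $g_x$. On the vertical line through $\omega_x$ its maximum is $g_x$. Integrating these relations and using $\kappa^2\rho^2/\sigma\gg N^{1/4}$ gives
$$
\begin{aligned}
\operatorname{Re}f_x(w_s)-g_x&\ge N^{1/4}|s-s_x|/\rho&&\text{if }|s-s_x|\ge\rho,\\
\operatorname{Re}f_x(s_x+it)-g_x&\le-N^{1/4}(1+t^2)&&\text{if }\big||t|-\operatorname{Im}\omega_x\big|\ge\rho.
\end{aligned}\tag{S3}
$$

**Eigenvalues.** The eigenvalues of $A+W_P$ are determinantal with kernel [13]
$$
\mathcal K(x,x')=\frac1{(2\pi i)^2\sigma}\oint dz\int dw\,\frac{e^{f_{x'}(w)-f_x(z)}}{w-z}.
$$
The $z$ contour encircles all $a_i$, and the $w$ contour is an upward vertical line outside it.

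Take the $z$ contour to be the boundary of $\{h>1\}$. It has length at most $8n$, because it stays within distance one of the $a_i$ and meets each horizontal line at most $2n$ times. Move the $w$ line to $\operatorname{Re}w=s_{x'}$. The residues at $z=w$ contribute
$$
\frac1{2\pi i\sigma}\int_{\bar\omega_{x'}}^{\omega_{x'}}e^{f_{x'}(w)-f_x(w)}dw=(1+o(1))\,e^{g_{x'}-g_x}\,\frac{\sin[(x-x')\operatorname{Im}\omega_{x'}/\sigma]}{\pi(x-x')}.
$$
Here we used $\operatorname{Re}f_x(\omega_{x'})-g_x=O(\Delta^2/\sigma\kappa^2)=o(1)$.

In the remaining double integral the exponential has modulus at most $e^{g_{x'}-g_x}$. The contours cross at an angle of at least $c\kappa$, and $|dz|\le3\,ds/\kappa$ near the crossings. The regions within $\rho$ of the saddles therefore contribute at most $Ce^{g_{x'}-g_x}\rho/(\sigma\kappa^2)$. By (S3), the rest is smaller than $e^{g_{x'}-g_x}$ times any inverse power of $N$. Since $\rho/(\sigma\kappa^2)=o(1/\Delta)$, part (i) follows.

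**Eigenvectors.** Change variables to one eigenvalue $x$, its eigenvector $u$, and the compression to $u^\perp$. Relative to $dx$ and the uniform probability measure on the sphere, the density of eigenpairs is
$$
\frac{\sigma^{1-n}\,\mathcal D(u)}{(n-1)!\sqrt{2\pi\sigma}}\exp\Big[-\frac{\|(A-x)u\|^2}\sigma+\frac{(u^\dagger(A-x)u)^2}{2\sigma}\Big].\tag{S4}
$$
The Jacobian $\mathcal D(u)$ is the mean squared determinant of the compression of $A+W_P-x$ to $u^\perp$.

The compression of $A$ has characteristic polynomial $p_u(w)=p(w)\,u^\dagger(w-A)^{-1}u$. The duality for GUE characteristic polynomials [19] reads
$$
\mathcal D(u)=-\frac1{2\sigma}\,\mathbb E\big[(w-w')^2p_u(w)p_u(w')\big],
$$
where $w,w'$ are independent copies of $x+i\sqrt\sigma\,\xi$, with $\xi$ a real standard Gaussian.

Shift both integrals to $\operatorname{Re}w=s_x$, and use $|p_u(w)|\le|p(w)|/|\operatorname{Im}w|$. Since $|p_u|$ increases with $|\operatorname{Im}w|$, we may replace $|\operatorname{Im}w|<\sqrt\sigma$ by $\sqrt\sigma$ at the cost of a constant. By (S3), $\mathcal D(u)\le N^Ce^{2g_x}$ for all $u$.

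A Hubbard–Stratonovich transformation turns the exponential in (S4) into
$$
\sqrt{\frac2{\pi\sigma}}\int ds\,\exp\Big[-u^\dagger\Sigma_s^{-1}u-\frac{\operatorname{Re}(w_s-x)^2}\sigma\Big],\qquad\Sigma_s=\sigma|A-w_s|^{-2}.
$$
Let $\mathbb P_s$ be the law of the direction of $\sqrt\sigma(A-w_s)^{-1}\xi$, where $\xi$ is now a standard complex Gaussian vector. Its density on the sphere is $(u^\dagger\Sigma_s^{-1}u)^{-n}/\det\Sigma_s$. Use $e^{-t}\le(n/e)^nt^{-n}$ and $\det\Sigma_s=\sigma^n|p(w_s)|^{-2}$. The density of eigenvalues violating (4) is then at most
$$
N^C\int ds\;e^{-2(\operatorname{Re}f_x(w_s)-g_x)}\;\mathbb P_s\big(\text{(4) fails}\big).
$$

The range $|s-s_x|>\rho$ is negligible by (S3). In the remaining range,
$$
\operatorname{Tr}\Sigma_s=1,\qquad\|\Sigma_s\|\le2\sigma/\kappa^2,\qquad(A-\omega)(A-w_s)^{-1}=1+O(\rho/\kappa^2).
$$
Gaussian concentration gives $\big|\|B\xi\|-\|B\|_2\big|\le N^\nu\|B\|$ except with probability $Ce^{-cN^{2\nu}}$. Apply this to $B=\sqrt\sigma(A-w_s)^{-1}$ and to $B=Y(A-\omega)(A-w_s)^{-1}$. Together these imply (4), which proves (ii). ∎

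## III. Level curves

Here we prove Proposition 2. We ignore the finitely many energies at which $A(E)$ is undefined.

**Sum rule.** For $\operatorname{Im}E>0$, Eq. (3) has a unique solution with $\operatorname{Im}M>0$, and it is analytic in $E$ [20]. Its imaginary part gives $\sigma\|PMP\|_2^2\le1$, so $|\omega|\le1$. Also $-E\omega\to\sigma n$ as $E\to i\infty$. Thus $\omega$ is the Stieltjes transform of an absolutely continuous measure of mass $\sigma n$.

Boundary values with positive imaginary part solve (3). Conversely, solutions at real $E$ continue analytically, because $F'\ne0$ by (S2). Hence
$$
\int\frac{\kappa(E)}{\pi\sigma}\,dE=n.\tag{S5}
$$
At real $E$ with $\kappa>0$ we have $\sigma\|PMP\|_2^2=1$, which forces $|E|\le\|K\|+3$.

Call $E$ *good* if $\kappa\ge N^{-\nu}$ and $E\notin\mathcal B$. Since $\kappa\le1$ and $\sigma n=N^{-o(1)}$, the good energies carry all but $o(n)$ of (S5).

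**Stability.** Fix a good $E_0$, with data $\omega_0,\kappa_0,M_0$, and let $\Delta=\pi\sigma/\kappa_0$. From $\operatorname{Im}M_0=\kappa_0M_0PM_0^\dagger=\kappa_0M_0^\dagger PM_0$ we get
$$
q\equiv\sigma\|M_0P\|_2^2=\sigma\|PM_0\|_2^2\ge1,\qquad\|M_0P\|^2,\ \|PM_0\|^2\le\|M_0\|/\kappa_0.
$$
Also $\|PM_0P\|\le1/\kappa_0$ and $q\le N^2$. Consider the box $|\zeta|\le2\ell\Delta$, $|E-E_0|\le2\ell\Delta/q$.

For $E$ in the box and $|w-\omega_0|\le N^{-1/2}$, put $M'=(K-E-wP)^{-1}$. Resolvent expansions, first in $w$ and then in $E$, give $\|M'\|\le2N^{1-\delta}$. They also show that $\sigma\|M'P\|_2^2$ and $\sigma\|PM'\|_2^2$ equal $q(1+o(1))$.

Consequently $F(w)=w-\sigma\operatorname{Tr}PM'$ changes by $O(\Delta)$ between $E_0$ and $E$. At $E_0$ we have $|F'(\omega_0)|\ge2\kappa_0^2$ and $|F''|\le C/\kappa_0$ on the disc. So $|F|\ge\kappa_0^2N^{-1/2}\gg\Delta$ on its boundary. By Rouché's theorem, $\omega(E)$ exists and lies in the disc.

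**Slopes.** An eigenvector $\psi$ of $K+W_P-\zeta P$ with energy $E$ in the box has $P\psi\ne0$, since $M(E)$ exists. Normalize $u=P\psi$ to unit length. Then
$$
(A(E)+W_P)u=\zeta u,\qquad\psi=M(E)(A(E)-\omega(E))u,\qquad\frac{dE}{d\zeta}=-\frac1{\|\psi\|^2}.
$$
Apply (4) with $Y=M(E)P$. Since $N^\nu\sqrt\sigma\|Y\|=o(1)$, it gives $\|\psi\|^2=q(1+o(1))$.

The parts of the curves where this fails have expected total extent at most $e^{-N^\nu}$ in the $E$ direction. On them $\|\psi\|\le N$, because $(A-\omega)u=(\zeta-\omega-W_P)u$. With probability $1-o(1)$, their extent in both directions is therefore below $N^{-10}$.

On this event, every curve in the box has slope $-(1+o(1))/q$ up to a negligible displacement. Following the curves matches the eigenvalues $\zeta_j$ of $A(E_0)+W_P$ one to one with levels $E_0+\zeta_j(1+o(1))/q+o(\Delta/q)$ of $K+W_P$. By Proposition 1(i), the rescaled levels in
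$$
I=[E_0,E_0+\ell\Delta/q)
$$
converge to the sine process on $[0,\ell]$.

With probability $1-o(1)$, each of these levels has weight $\|P\psi_\alpha\|^2=(1+o(1))/q$. Indeed, by Fubini's theorem the corresponding statement holds at some deterministic $\zeta\in[0,N^{-2}]$. Shifting $W_P$ by $\zeta P$ changes its law by at most $\zeta\sqrt{n/\sigma}=o(1)$ in total variation.

**Counting.** We may assume $0\le f\le1$. Choose a compact set of good energies carrying all but $o(n)$ of (S5). Cover it from left to right by disjoint windows $I$, each starting at the first point not yet covered. Each window carries weight $(1+o(1))\ell/q$ in (S5).

By ergodicity of the sine process, the sum of $\|P\psi_\alpha\|^2f(R_\alpha)$ over a window is at least $\mu_{\rm GUE}(f)\ell/q$, up to a deficit of mean $(\varepsilon_\ell+o(1))\ell/q$. Here $\varepsilon_\ell\to0$ as $\ell\to\infty$. Sum over the windows, then let $L\to\infty$ and $\ell\to\infty$. This gives
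$$
\mathbb E\Big[n\mu_{\rm GUE}(f)-\sum_\alpha\|P\psi_\alpha\|^2f(R_\alpha)\Big]_+=o(n).
$$
The same holds for $1-f$. Since $\sum_\alpha\|P\psi_\alpha\|^2=n$, Eq. (5) follows. ∎

## IV. Absence of dark states

Here we prove Proposition 3. Put
$$
U=\frac V{2L},\qquad\alpha=\Lambda^{-2},\qquad\Gamma=\alpha(P+UPU),\qquad\eta_0=N^{-\theta/3}.
$$
The damped Green function is $G=(H-i\Gamma-z)^{-1}$, with $z=E+i\eta_0$.

**Lemma B.** *Uniformly in $|E|\le L^C$, $\ \mathbb E\|G\|_2^2\le N^{1+o(1)}$.*

*Proof of Proposition 3.* Let $\eta=N^{-1+\delta}$. Choose a maximal set of dark energies $E_1<\dots<E_d$ separated by at least $\eta N^{2\nu}$. Then $|\mathcal B|\le2d\eta N^{2\nu}$.

There are unit vectors with $\|(K-E_i-\omega(E_i)P)\psi_i\|\le\eta$. Taking imaginary parts gives $\|P\psi_i\|^2\le\eta N^\nu$. Hermiticity of $K$ then gives
$$
|E_i-E_j|\,|\psi_i^\dagger\psi_j|\le4\eta N^\nu,\qquad\text{so}\qquad|\psi_i^\dagger\psi_j|\le\frac{4N^{-\nu}}{|i-j|}.
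$$
The Gram matrix of the $\psi_i$ thus has norm at most $3/2$.

Projecting the defining inequality onto $P$ yields $\gamma\|PV\psi_i\|\le L^C\sqrt{\eta N^\nu}$. Since $\gamma\ge N^{-1/2+\theta}$, we obtain $\|PU\psi_i\|\le N^{-\theta/2}$.

For $|E-E_i|\le\eta_0$ it follows that $\|(H-i\Gamma-z)\psi_i\|\le2\eta_0$, and hence $\|G^\dagger\psi_i\|\ge1/(2\eta_0)$. Summing over $i$ and integrating gives
$$
\int_{|E|\le L^C}\|G\|_2^2\,dE\ge\frac d{3\eta_0}.
$$
By Lemma B, $\mathbb E\,d\le N^{1+o(1)}\eta_0$. Therefore $\mathbb E|\mathcal B|\le N^{\delta+2\nu-\theta/3+o(1)}\le N^{-\theta/5}$. ∎

*Proof of Lemma B.* We must show that $x_j=\sigma\mathbb E\|P_jG\|_2^2$ is at most $N^{o(1)}$ for every sector $j$.

**Rate inequality.** We use a two-resolvent equation of the kind familiar from band matrices [21]. Define
$$
\omega_j=\sigma\mathbb E\operatorname{Tr}P_jG,\qquad\bar M=\Big(K_0+\gamma V-i\Gamma-z-\sum_j\omega_jP_j\Big)^{-1}.
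$$
Then $G=\bar M-\bar M(W+\sum_j\omega_jP_j)G$, and $\|G\|,\|\bar M\|\le1/\eta_0$.

With $\mathcal S[Y]=\sigma\sum_jP_j\operatorname{Tr}P_jY$, Gaussian integration by parts gives
$$
\mathbb E\,WG=-\mathbb E\,\mathcal S[G]G,\qquad\mathbb E\,WGG^\dagger=-\mathbb E\,\mathcal S[G]GG^\dagger-\mathbb E\,\mathcal S[GG^\dagger]G^\dagger.
$$
By the Poincaré inequality, $\sigma\operatorname{Tr}P_jG$ and $\sigma\operatorname{Tr}P_jGG^\dagger$ have variance $O(N^{-2}\eta_0^{-6})$. Up to errors of norm $O(LN^{-1}\eta_0^{-7})\le N^{-1/2}$, we obtain
$$
\mathbb EG=\bar M,\qquad\mathbb EGG^\dagger=\bar M\Big(1+\sum_jx_jP_j\Big)\bar M^\dagger.
$$
For any deterministic $0\le B\le2$ this implies
$$
\sum_jc_j(B)\,x_j\le1+\sigma\mathbb E\operatorname{Tr}BGG^\dagger,\qquad c_j(B)=\sigma\|B^{1/2}\bar MP_j\|_2^2.\tag{S6}
$$

Put $\upsilon_j=\eta_0+\operatorname{Im}\omega_j$ and $\Upsilon=\Gamma+\sum_j\upsilon_jP_j$. Then
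$$
\operatorname{Im}\bar M=\bar M\Upsilon\bar M^\dagger=\bar M^\dagger\Upsilon\bar M,\qquad\sigma\operatorname{Tr}P_j\operatorname{Im}\bar M\le\upsilon_j.
$$
It follows that $\sigma\|P_i\bar MP_j\|_2^2\le\min(\upsilon_i/\upsilon_j,\upsilon_j/\upsilon_i)\le1$. In particular $|\omega_j|\le2$. Using also $\operatorname{Im}G\ge G^\dagger\Gamma G$, we find
$$
\sigma\|\bar M\|_2^2\le L^2,\qquad\|\bar M^{-1}\|\le L^C,\qquad\sigma\mathbb E\operatorname{Tr}\Gamma GG^\dagger\le2L.\tag{S7}
$$
The last bound gives $x_k\le2L/\alpha$.

**Weak fields, $2L\gamma\le\alpha$.** The part of $\bar M^{-1}$ that is not block diagonal comes from $\gamma V-i\Gamma$, which has norm at most $3\alpha$. Hence
$$
\|[P_j,\bar M]\|_1\le6\alpha\|\bar M\|_2^2\le6L^2N/\Lambda.
$$
For $j\ne k$, Lemma A and $\|U\|\le1$ give
$$
\|PU\bar MP_j\|_1\ge\frac{\|PUP_j\|_2^2}{\|\bar M^{-1}\|}-\frac{6L^2N}\Lambda\ge NL^{-C}.
$$
So $\|PU\bar MP_j\|_2^2\ge NL^{-C}$ and $c_j(\Gamma)\ge\Lambda^{-4}$. By (S6) and (S7), $x_j\le\Lambda^5$.

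**Stronger fields, $2L\gamma>\alpha$.** Suppose $x_j\le\Xi$ on a nonempty proper set $\mathcal C$ of sectors, with $\Xi\ge1$. The definition of $G$ gives
$$
\gamma P_{\mathcal C}VG=P_{\mathcal C}-(K_0+W-z)P_{\mathcal C}G+iP_{\mathcal C}\Gamma G.
$$
With (S7), this yields $\sigma\mathbb E\|P_{\mathcal C}UG\|_2^2\le L^C\alpha^{-2}\Xi$. For $B=P_{\mathcal C}+UP_{\mathcal C}U$, Eq. (S6) then gives
$$
\sum_jc_j(B)x_j\le\Lambda^5\Xi.\tag{S8}
$$

Let $\mathcal F$ be spanned by the range of $P_{\mathcal C}$ and the right singular vectors from Lemma A. On $\mathcal F$ we have $\varphi^\dagger B\varphi\ge\|\varphi\|^2/(9L^2)$. Let $\mathcal J=\{j:x_j>\Lambda^7\Xi\}$, and suppose that
$$
\dim\mathcal F+\operatorname{rank}P_{\mathcal J}-N\ge\chi N/(4L).
$$
Then $\mathcal F$ meets the range of $\bar MP_{\mathcal J}$ in a subspace of at least this dimension. Since $\|\bar M^{-1}\|\le L^C$, we get $\sum_{j\in\mathcal J}c_j(B)\ge L^{-C}/\Lambda$. This contradicts (S8).

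The supposition is therefore false. Using $n_j=N/L+O(\sqrt N)$, we conclude that
$$
L-|\mathcal J|\ge|\mathcal C|+\tfrac12\chi\,m(\mathcal C).
$$
So the bound $\Lambda^7\Xi$ holds on a larger set of sectors. Starting from $\mathcal C=\{k\}$, the set grows geometrically until it contains half the sectors, and then its complement shrinks geometrically. After $O(\chi^{-1}\ln L)$ steps, every $x_j$ is at most $\Lambda^{O(\ln^3L)}=N^{o(1)}$. ∎

## V. Poisson regime

Here we prove part (b). Let $H_k$ be the restriction of $H_0=K_0+W$ to sector $k$. Let $\kappa_k(E)$ be the imaginary part of its self energy, and put $d_k=\kappa_k/(\pi\sigma)$.

**No sector dominates.** Take $r=\lceil\ln^{b+1}L\rceil$, so that $1/\lambda_r=L^{o(1)}$. In sector $k$, the term $D_r$ contributes $L\lambda_r\sum_ct_cB_c$ to $K_0$. The $2^r$ numbers $t_c$ are independent and uniform in $[-1,1]$. The matrices $B_c=P_k(|c\rangle\langle c|\otimes1)P_k\ge0$ sum to $P_k$ and have rank at most $2^{-r}N$.

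We use Wegner's argument [22]. As $t_c$ increases, at most $\operatorname{rank}B_c$ eigenvalues cross any given energy. For an interval $I$ this gives
$$
L\lambda_r\int dt_c\operatorname{Tr}B_c1_I(K_0)\le2^{-r}N|I|.
$$
Summing over $c$, the mean number of sector eigenvalues of $K_0$ in $I$ is at most $N|I|/(2L\lambda_r)$.

Changing one $t_c$ changes this number by at most $2^{1-r}N$. Take $|I|=\sigma N/L$. By McDiarmid's inequality, the number exceeds $2N|I|/(L\lambda_r)$ with probability at most $\exp[-2^r/(2L^4\Lambda^2)]$. Since $\ln\Lambda=O(\ln^bL)$, a union bound covers all sectors and a grid of such intervals.

If $\kappa_k\ge|I|$, insert this bound into $h=1$ to get $\kappa_k\le C\sigma N/(L\lambda_r)$. If $\kappa_k<|I|$, the same inequality is immediate. With probability tending to one, therefore,
$$
d_k(E)\le NL^{-1+o(1)}\quad\text{for all }k,E.\tag{S9}
$$
We fix $K_0$ with this property.

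**Superposition.** Divide $[-L^C,L^C]$ into cells $J$ of length $N^{-4\nu}$. Call $k$ *active* in $J$ if $\max_J\kappa_k\ge N^{-\nu}$. By (S2), $\kappa_k^3$ is Lipschitz with constant $3/2$. So an active sector has $\kappa_k\ge N^{-\nu}/2$ on $J$ and on its neighbours.

Let $d(E)$ be the sum of $d_k$ over active sectors. By (S5), $\int d=(1-o(1))N$. By Proposition 1(i), the active levels have mean density $(1+o(1))d$.

Centered terms with disjoint supports are orthogonal under the trace. Hence the levels of $H_0$ have variance $O(L\ln^2L)$, and all but $o(N)$ of $\int d$ comes from an interval of length $2L^{2/3}$. Within that interval, the energies with $d\le NL^{-3/4}$ contribute $o(N)$. At the remaining energies, (S9) gives $\max_kd_k/d\to0$.

Cover these energies, up to weight $o(N)$, by disjoint windows of length $\ell/d$, each lying in one cell. By Proposition 1(i), active sector $k$ places a level in a window with probability $(1+o(1))\ell d_k/d$, at an asymptotically uniform position. It places two or more with probability $O((\ell d_k/d)^2)$. The sectors are independent, so the active levels converge to a Poisson process in each window.

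**Effect of the fields.** In cell $J$, let $Q$ project onto the inactive sectors, and set $H_J=H_0+\gamma QVQ$. This has the same active blocks as $H_0$. By Sylvester's law of inertia, $H$ and $H_J$ have equally many levels below $E$ whenever
$$
Y_E=|H_J-E|^{-1/2}(H-H_J)|H_J-E|^{-1/2}
$$
has norm less than one.

Let $\varphi(x)=1/\max(|x-E|,N^{-2})$. If $E$ is at least $N^{-2}$ from the spectrum of $H_J$, then
$$
\|Y_E\|_2^2\le2\gamma^2\sum_{k\text{ active}}\operatorname{Tr}\big[\varphi(H_k)\,P_kV(1-P_k)\varphi(H_J)VP_k\big].
$$
The factor following $\varphi(H_k)$ is independent of $W_k$.

Apply (4) with $Y=e^\dagger(A-\omega)^{-1}$ for a unit vector $e$, together with Proposition 1(i). This bounds the mean spectral density of $H_k$ in the state $e$ by $N^{4\nu}$ on $J$ and its neighbours. Therefore $\|\mathbb E\varphi(H_k)\|\le N^{5\nu}$.

Also $\int_J\operatorname{Tr}\varphi(H_J)\,dE\le CN\ln N$. Sum over the at most $N^{5\nu}$ cells. The set of energies where the two counting functions differ then has expected measure at most
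$$
\gamma^2N^{1+11\nu}+2N^{-1+5\nu}\le N^{-\theta}.
$$

With probability $1-o(1)$, this set has measure at most $N^{-\theta/2}$. The windows in which it occupies a fraction above $N^{-\theta/4}$ then have total length at most $N^{-\theta/4}$. Since $d\le L/\sigma$, they carry weight $o(N)$. In every other window, each level of $H_J$ away from the endpoints lies within $o(1/d)$ of the level of $H$ with the same index.

As $L\to\infty$ and then $\ell\to\infty$, the active levels thus account for all but a vanishing fraction of the levels of $H$. Each remaining level affects at most three gap ratios. The law of large numbers for the Poisson process in each window now gives $\langle f\rangle\to\mu_{\rm P}(f)$ in probability. ∎
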